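# The effective Maxwell equations produced by perfect conductors: a closure theorem for thin layers and bulk media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize all weak limits of Maxwell's equations outside perfect conductors that concentrate on a given compact set. No periodicity, regularity or scaling is assumed. From this we obtain the complete list of interface conditions generated by thin periodic layers, and of effective laws generated by periodic bulk structures. They are the limits of finite systems of two-dimensional scalar waves, coupled to the field by an arbitrary real linear constraint. At one real frequency, reciprocity is the only restriction. In the time domain, passivity, reciprocity and relativistic causality are not sufficient: a hydrodynamic plasma can be made from conductors and vacuum if and only if its sound speed is at most $\sqrt{2/3}$ times the speed of light.

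## 1. Introduction

### 1.1 Previous work

Which effective equations can a fine structure of perfect conductors produce? For thin periodic layers, Delourme and Hewett [6] obtained transparency, polarization and reflection. Schweizer and Wiedemann [14] gave general sufficient conditions for these three outcomes. Recently [15] they derived a fourth law, containing tangential derivatives, for wires of critical radius. Its bulk analogue is due to Bouchitté and Felbacq [1].

In the bulk, split rings produce artificial magnetism [2, 11]. Milton [12] used hierarchical metamaterials to obtain any real symmetric permittivity and permeability at one frequency. Local conservation laws give necessary conditions on arbitrary designs (Kuang and Miller [9]).

The set of *all* limits is known for scalar Dirichlet problems (Dal Maso and Mosco [4]) and for static diffusion and elasticity (Camar-Eddine and Seppecher [3]). Milton and Seppecher [13] proposed the corresponding program for electromagnetism and carried out first steps formally, at fixed frequency. To my knowledge, no such characterization was known for Maxwell's equations, even for periodic layers. We give one for perfect conductors in vacuum.

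### 1.2 Setting

The speed of light is $1$. Let $X$ be $\mathbb R^3$, $\mathbb R^3/\eta\mathbb Z^2$ or $\mathbb R^3/\eta\mathbb Z^3$, where $\mathbb R^2$ is identified with $\{x_3=0\}$. Fields are real unless stated otherwise. Put
$$V=H(\operatorname{curl};X),\qquad A_\lambda=\operatorname{curl}\operatorname{curl}+\lambda:V\to V^*.$$
A *conductor* is any compact set $\Sigma\subset X$. All conductors that we construct have smooth boundary. Let $V_\Sigma$ be the closure of $C_c^\infty(X\setminus\Sigma)$ in $V$. Maxwell's equations with source $f\in V^*$ read
$$A_\lambda E+J=f,\qquad E\in V_\Sigma,\qquad \operatorname{supp}J\subset\Sigma. \tag{1}$$

For $\lambda=-\omega^2$ this is the time-harmonic system of [14], split into real and imaginary parts.

For $\lambda>0$ it is the Laplace transform of the time-dependent system, and it has a unique solution $E=R_\Sigma(\lambda)f$. The functions $s\mapsto(s+\lambda)^{-1}$ span a dense subspace of $C_0[0,\infty)$. Hence weak convergence of $R_{\Sigma_m}(\lambda)$ for all $\lambda>0$ is equivalent to weak convergence of the propagators $\sin(t\sqrt{L_m})/\sqrt{L_m}$, where $L_m$ is $\operatorname{curl}\operatorname{curl}$ outside $\Sigma_m$.

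We have $\|R_\Sigma(\lambda)\|\le\max(1,1/\lambda)$, and the resolvent identity gives equicontinuity in $\lambda$. So the families $R_\Sigma$ lie in a **compact metrizable** space for pointwise weak convergence.

Conductors $\Sigma_m$ *concentrate on* a compact set $D$ if every neighbourhood of $D$ contains $\Sigma_m$ for large $m$. A finite family
$$(\lambda_k,E_k,J_k)\in(\mathbb R\setminus\{0\})\times V\times V^*,\qquad 1\le k\le K,$$
is *attainable on $D$* if, for one such sequence of conductors, there are solutions $(E_k^m,J_k^m,f_k^m)$ of (1) with $\lambda=\lambda_k$ and
$$E_k^m\rightharpoonup E_k\ \text{ in }V,\qquad f_k^m\to f_k:=A_{\lambda_k}E_k+J_k\ \text{ in }V^*.$$
For $\lambda_k>0$ this just says $R_{\Sigma_m}(\lambda_k)f_k\rightharpoonup E_k$.

### 1.3 The closure theorem

Let $\mathcal P$ be the set of $(u,p)\in\mathbb R^K\times(\mathbb R^3)^K$ such that $p_1,\dots,p_K$ lie in a common plane through $0$.

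**Theorem 1.** *Let $D\subset X$ be compact.*

*(a) A finite family is attainable on $D$ if and only if every $J_l$ is supported in $D$ and there is a compactly supported finite measure $\mu\ge0$ on $D\times\mathcal P$ such that*
$$\langle J_l,\varphi E_k\rangle=\int\Big[\varphi(x)(\lambda_lu_ku_l+p_k\cdot p_l)+u_k\,\nabla\varphi(x)\cdot p_l\Big]\,d\mu \tag{2}$$
*for all $k,l$ and all $\varphi\in C_c^\infty(X)$. One can then arrange*
$$\limsup_m\|E_k^m-E_k\|_V^2\le\int(u_k^2+|p_k|^2)\,d\mu. \tag{3}$$

*(b) A family of operators $R(\lambda):V^*\to V$, $\lambda>0$, is a limit of resolvents of conductors concentrating on $D$ if and only if all finite families $E_k=R(\lambda_k)f_k$, $J_k=f_k-A_{\lambda_k}E_k$ satisfy the condition in (a).*

Between two close conducting plates, Maxwell's equations reduce to a scalar wave equation for a voltage $u$ and a flux $p$ tangent to the plates. The right side of (2) is the energy balance of such waves. The theorem says that this balance is the only obstruction.

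### 1.4 All interface conditions and all bulk laws

Let $d\in\{2,3\}$, $X=\mathbb R^3/\mathbb Z^d$ and $D=\mathbb R^d/\mathbb Z^d$. For $d=2$, $D$ is the interface $\{x_3=0\}$. We decompose complex fields into Fourier modes with factors $\chi_\xi=\exp(i\xi\cdot x)$, $\xi\in2\pi\mathbb Z^d$.

For $d=3$, a mode is $E=\chi_\xi e$, $J=\chi_\xi j$ with $e,j\in\mathbb C^3$.

For $d=2$, the norm of a mode $\chi_\xi E(x_3)$ in $V$ is equivalent to $\|(E_1,E_2)\|_{H^1(\mathbb R)}+\|E_3\|_{L^2(\mathbb R)}$. It therefore has a trace $e=(E_1,E_2)(0)$. The modes of $V^*$ supported in $D$ are $J=\chi_\xi\,j\,\delta(x_3)$ with $j\in\mathbb C^2$. Up to a rotation and a factor, $j$ is the jump of the tangential magnetic field.

A *law* is a family of subspaces $\mathcal L(\lambda,\xi)\subset\mathbb C^d\times\mathbb C^d$, $\lambda>0$. Conductors concentrating on $D$ *generate* $\mathcal L$ if $R_{\Sigma_m}\to R$ and, for every source $f$ in mode $\xi$, the field $R(\lambda)f$ is the unique solution in that mode of
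$$A_\lambda E+J=f,\qquad\operatorname{supp}J\subset D,\qquad(e,j)\in\mathcal L(\lambda,\xi).$$

A *plate model* consists of planes $\Pi_1,\dots,\Pi_N\subset\mathbb R^d$ through $0$, with orthogonal projections $P_a$, and an arbitrary real subspace
$$\mathcal M\subset\mathbb R^d\times\prod_{a=1}^N(\mathbb R\times\Pi_a).$$
For $d=2$ every $\Pi_a$ equals $\mathbb R^2$. The associated *plate law* consists of the pairs $(e,j)$ for which there are $u_a\in\mathbb C$ and $p_a\in\Pi_a\otimes\mathbb C$ with
$$\big(e,(u_a,\;p_a-iu_aP_a\xi)_a\big)\in\mathcal M_{\mathbb C},\qquad\big(-j,(\lambda u_a-i\xi\cdot p_a,\;p_a)_a\big)\in\mathcal M^\perp_{\mathbb C}. \tag{4}$$
These are the Euler–Lagrange equations of
$$q(e)=\min\Big\{\sum_a\big(\lambda|u_a|^2+|b_a+iu_aP_a\xi|^2\big):\ (e,u,b)\in\mathcal M_{\mathbb C}\Big\}. \tag{5}$$
Thus a plate law is the self-adjoint relation of a nonnegative form defined on a subspace of $\mathbb C^d$. In particular it has dimension $d$, and $j\cdot\bar e\ge0$ on it.

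**Theorem 2.** *Every sequence of $\eta_m\mathbb Z^d$-periodic conductors concentrating on $D$, with $1/\eta_m\in\mathbb N$ and $\eta_m\to0$, has a subsequence that generates a law. For a law $\mathcal L$ the following are equivalent.*

1. *$\mathcal L$ is generated by smooth periodic conductors with periods $\eta_m\to0$, contained in $\{0<x_3<\eta_m\}$ if $d=2$.*
2. *$\mathcal L$ is generated by some conductors, periodic or not.*
3. *On each finite set of pairs $(\lambda,\xi)$, $\mathcal L$ coincides with a plate law.*

For $d=2$ the previously known laws are the first members of this list.

- With $N=0$, the subspace $\mathcal M$ is $\mathbb R^2$, a line or $\{0\}$. These give the transparent, polarizing and reflecting interfaces of [14].
- With $N=1$ and $\mathcal M=\{e_1=\sqrt L\,b_1\}$, where subscripts denote components, one gets $j_2=0$ and $\lambda e_1=L(\lambda+\xi_1^2)j_1$. This is the law of [15] for critical perfectly conducting wires.

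### 1.5 Two consequences

Consider the hydrodynamic plasma
$$\partial_tE=\operatorname{curl}H-w,\quad\partial_tH=-\operatorname{curl}E,\quad\partial_tw=E-\beta\nabla\varrho,\quad\partial_t\varrho=-\beta\operatorname{div}w.$$
It is the standard formal model for connected wire meshes [10]. Its law is
$$e=j+\beta^2\lambda^{-1}(\xi\cdot j)\,\xi. \tag{6}$$
For every $\beta\in[0,1]$ it conserves energy, is reciprocal, and propagates no faster than light.

**Theorem 3.** *Let $d=3$. The law (6) is generated by conductors if and only if $\beta^2\le2/3$.*

At one real frequency such restrictions disappear. A *reciprocal law on $D$* is a subspace of $\{(E,J)\in V\times V^*:\operatorname{supp}J\subset D\}$ that is maximal with the property
$$\langle J,E'\rangle=\langle J',E\rangle\quad\text{for any two of its elements.} \tag{7}$$
An example is $J=YE$ for any bounded symmetric $Y:V\to V^*$ whose values are supported in $D$. This includes sign-changing, anisotropic and fully nonlocal laws.

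Call $D$ *quasiconvex* if any two of its points are joined within $D$ by a path of length at most a constant times their distance.

**Theorem 4.** *Let $D$ be compact and quasiconvex, let $\lambda=-\omega^2<0$, and let $\mathcal L$ be a reciprocal law on $D$. There are conductors concentrating on $D$ with these properties.*

*(a) If, along a subsequence, solutions of (1) satisfy $E^m\rightharpoonup E$ and $f^m\to f$, then $(E,f-A_\lambda E)\in\mathcal L$.*

*(b) A dense subset of $\mathcal L$ arises in this way, along the whole sequence.*

*Conversely, any two such limits along the same sequence of conductors satisfy (7).*

Like the theorems of [14, 15], part (a) assumes weak convergence. We claim no uniform bound for a fixed source at real frequency. For $\lambda>0$ no such assumption is needed. Our constructions use iterated limits and give no rates.

## 2. Necessity in Theorem 1(a)

We use H-measures (Tartar [16], Gérard [7]) in the following form. Let $w^m\rightharpoonup0$ in $L^2(X;\mathbb R^M)$. Along a subsequence there are a finite measure $\mu_0$ on $X\times S^2$ and a bounded field $Q(x,n)$ of real symmetric positive semidefinite matrices such that
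$$\int\varphi\,w^m\otimes w^m\to\int\varphi\,Q\,d\mu_0\qquad(\varphi\in C_c(X)).$$
If $B_i$ are constant real matrices and $\sum B_i\partial_iw^m$ is precompact in $H^{-1}_{\rm loc}(U)$, then $(\sum n_iB_i)Q=0$ almost everywhere on $U\times S^2$. Here $Q\mu_0$ is the real part of the H-measure.

Let the family be attainable. Put $\tilde E_k=E_k^m-E_k$ and $\tilde B_k=\operatorname{curl}\tilde E_k$. Then
$$J_l^m=J_l-A_{\lambda_l}\tilde E_l+o(1)\quad\text{in }V^*.$$
Hence $J_l^m\rightharpoonup J_l$, so $\operatorname{supp}J_l\subset D$. Since $\varphi E_k^m\in V_{\Sigma_m}$, we have $\langle J_l^m,\varphi E_k^m\rangle=0$. Therefore
$$\langle J_l,\varphi E_k\rangle=\lim_m\int\varphi(\lambda_l\tilde E_k\cdot\tilde E_l+\tilde B_k\cdot\tilde B_l)+\nabla\varphi\cdot(\tilde E_k\times\tilde B_l). \tag{8}$$

Take $w^m=(\tilde E_k,\tilde B_k)_k$. The fields $\operatorname{curl}\tilde E_k$ are bounded in $L^2$, and $\operatorname{div}\tilde B_k=0$. So every vector in the range of $Q(x,n)$ has the form $(u_kn,h_k)_k$ with $h_k\perp n$.

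Outside $D$, $\operatorname{curl}\tilde B_k+\lambda_k\tilde E_k\to0$ locally in $V^*$. As $\lambda_k\ne0$, both $\operatorname{div}\tilde E_k$ and $\operatorname{curl}\tilde B_k$ are precompact in $H^{-1}_{\rm loc}(X\setminus D)$. Thus $Q=0$ there.

Each column of $Q^{1/2}$ defines a bounded map $(x,n)\mapsto(x,u,p)\in D\times\mathcal P$, with $p_k=n\times h_k$. Let $\mu$ be the sum of the images of $\mu_0|_{D\times S^2}$ under these maps. Then (8) becomes (2). ∎

## 3. The wiring lemma

Fix an open set $U\subset X$. For a distribution $\nu$ put
$$\|\nu\|_\flat=\inf\{\|r\|_{L^1}+\|S\|_{L^1}:\ \nu=r+\operatorname{div}S,\ \ r,S\text{ compactly supported in }U\}.$$
Every $J\in V^*$ has the form $F+\operatorname{curl}H$ with $F,H\in L^2$. The distribution $\varphi\mapsto\langle J,\varphi E\rangle$ is then
$$E\cdot J=E\cdot F+\operatorname{curl}E\cdot H-\operatorname{div}(E\times H). \tag{9}$$
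By Fourier transform,
$$\|J\|_{V^*}^2=\|J\|_{H^{-1}}^2+\|\operatorname{div}J\|_{H^{-1}}^2\le\|F\|_2^2+\|H\|_2^2. \tag{10}$$

If $E\in V_\Sigma$ and $\operatorname{supp}J\subset\Sigma$, then $E\cdot J=0$. Our main tool is a quantitative converse.

**Lemma 5 (wiring).** *There is an absolute constant $C$ with the following property. Let finitely many $E_k\in C_c^\infty(X)$ and $J_l\in C_c^\infty(U)$ be given, and let $\delta>0$. Then there are a smooth conductor $\Sigma\subset U$, fields $E_k'\in V$ vanishing near $\Sigma$, and currents $J_l'\in V^*$ supported in $\Sigma$, such that*
$$\sum_k\|E_k'-E_k\|_V^2+\sum_l\|J_l'-J_l\|_{V^*}^2\le C\sum_{k,l}\|E_k\cdot J_l\|_\flat+\delta.$$

It suffices to make $\bigcup\operatorname{supp}J'_l$ a compact subset of $U$ that is disjoint from $\bigcup\operatorname{supp}E_k'$. A small smooth compact neighbourhood of it then serves as $\Sigma$.

We will use one computation repeatedly. Let $(t,y)\in\mathbb R\times\mathbb R^2$ be positively oriented Cartesian coordinates, and let $\zeta=y/\sigma(t)$ with $\sigma>0$ and $|\sigma'|\le2$. For a planar vector field $\alpha$ and a function $g$, both smooth and supported in the unit disc, put
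$$\zeta^*\alpha=\alpha_1(\zeta)\nabla\zeta_1+\alpha_2(\zeta)\nabla\zeta_2,\qquad W[g]=g(\zeta)\,\nabla\zeta_1\times\nabla\zeta_2.$$
The field $W[g]$ is divergence free and has flux $\int g$ in the $t$-direction. Moreover
$$\operatorname{curl}\zeta^*\alpha=W[\operatorname{curl}\alpha],\qquad\int|\zeta^*\alpha|^2\,dy\le5\|\alpha\|_{L^2(\mathbb R^2)}^2\quad\text{for each }t. \tag{11}$$
The bound follows from $|\zeta^*\alpha|^2=\sigma^{-2}(|\alpha|^2+\sigma'^2(\alpha\cdot\zeta)^2)$. It does not deteriorate when $\sigma$ is small. Recall also that a function in $C_c^\infty$ of a disc with integral zero is the curl of a field in $C_c^\infty$ of that disc.

### 3.1 An ideal transformer at a point

The next lemma is inspired by Guanella's transmission-line transformer [8].

Let $\Delta_1,\dots,\Delta_N\subset S^2$ be disjoint closed smooth discs. Let $g_a$ be a smooth function supported inside $\Delta_a$ with integral $1$. Put $W_a=g_a(x/|x|)\,x/|x|^3$, so that $\operatorname{div}W_a=\delta_0$.

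**Lemma 6 (junction).** *Suppose that in a ball $B$ about $0$,*
$$E_k=\nabla\Phi_k,\qquad J_l=\sum_aI_{la}W_a.$$
*Here $\Phi_k$ is smooth away from $0$, homogeneous of degree zero, and equal to a constant $v_{ka}$ near $\Delta_a$. Assume*
$$\sum_aI_{la}=0,\qquad\sum_av_{ka}I_{la}=0\qquad\text{for all }k,l. \tag{12}$$
*Then there are changes of the $E_k$ and $J_l$, compactly supported in $B$ and arbitrarily small in $V$ and $V^*$, after which $\bigcup\operatorname{supp}E_k$ and $\bigcup\operatorname{supp}J_l$ do not meet in $B$.*

*Proof.* **Rational data.** Let $M\subset\mathbb R^N$ be the span of $\mathbf 1=(1,\dots,1)$ and the vectors $v_k$. Then $I_l\perp M$. Approximate $M$ by a rational subspace $M'\ni\mathbf 1$ of the same dimension. Let $v_k'$ and $I_l'$ be the projections of $v_k$ on $M'$ and of $I_l$ on $M'^\perp$.

Choose $\theta_a$ homogeneous of degree zero, smooth away from $0$, and equal to $\delta_{ab}$ near $\Delta_b$. Choose $\chi\in C_c^\infty(B)$ equal to $1$ near $0$. Add
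$$\chi\sum_a(v'_{ka}-v_{ka})\nabla\theta_a\ \text{ to }E_k,\qquad\chi\sum_a(I'_{la}-I_{la})W_a\ \text{ to }J_l.$$
The second field lies in $L^{6/5}\subset H^{-1}$ and has smooth divergence. So both changes are small when $M'$ is close to $M$.

After shrinking $B$, we may therefore assume that there are vectors $w^1,\dots,w^L\in\mathbb N^N$ with
$$v_k=c_{k0}\mathbf 1+\sum_ic_{ki}w^i,\qquad I_l\cdot\mathbf 1=I_l\cdot w^i=0.$$
The entries of $w^i$ can be made positive by adding multiples of $\mathbf 1$. We now work with the homogeneous fields on $\mathbb R^3$, modify them in the unit ball, and rescale at the end.

**Winding.** In $\{|x|<1/2\}$ choose a small ball $O$ and cylinders $Z_1,\dots,Z_L$, with disjoint closures. Give each $Z_i$ coordinates $(t,y)\in[-3,3]\times\{|y|\le1\}$ by a similarity.

Join $O$ to the cone over $\Delta_a$ by an arc that traverses $Z_i$ exactly $w_a^i$ times. Each passage runs parallel to the axis, in the positive direction and away from the lateral boundary. In three dimensions the arcs can be chosen embedded and disjoint. Thicken them to disjoint tubes that are straight in the cylinders and agree with the cones for $|x|\ge3/4$.

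Continue $W_a$ inward through its tube as a smooth unit current $W_a'$. Take it axial and independent of $t$ in the cylinders, with $\operatorname{div}W'_a$ equal to one fixed bump function in $O$. Then $J_l^1=\sum_aI_{la}W_a'$ is divergence free. In $Z_i$ its total flux is $I_l\cdot w^i=0$. So it is the curl there of a transverse field $\alpha_{li}(y)$ compactly supported in $\{|y|<1\}$.

Let $h(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. Define $\phi_k$ near $O$ and the tubes as follows: $\phi_k=c_{k0}$ near $O$, $\nabla\phi_k=c_{ki}\nabla h$ inside $Z_i$, and $\nabla\phi_k=0$ elsewhere. At the outer end of tube $a$ its value is $c_{k0}+\sum_ic_{ki}w^i_a=v_{ka}$. Hence $\phi_k$ extends to a smooth function that equals $\Phi_k$ for $|x|\ge1$ and vanishes near the lateral boundaries of the cylinders.

**Pinching.** For small $r>0$ choose a smooth $\sigma:[-3,3]\to[r,1]$ with $|\sigma'|\le2$, equal to $r$ for $|t|\le1$ and to $1$ for $|t|\ge2$. Let $\zeta=y/\sigma(t)$. In $Z_i$, replace $\phi_k$ by $\phi_k(t,\zeta)$ and $J_l^1$ by $\operatorname{curl}\zeta^*\alpha_{li}$, both extended by zero where $|\zeta|>1$. Call the results $\phi_k^r$ and $J^r_l$.

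Points have zero capacity in the plane. So there are $\psi_r\in C_c^\infty(\{|y|<1\};[0,1])$, equal to $1$ on $\{|y|\le r\}$, with $\|\nabla\psi_r\|_2\to0$ as $r\to0$. Set
$$E_k^r=\nabla\phi_k^r-\sum_ic_{ki}\,1_{Z_i}\,\psi_r(y)\,\nabla h.$$
This field vanishes near $O$ and near the pinched tubes, which carry all the $J_l^r$. Also $\|\operatorname{curl}E_k^r\|_2\to0$.

In the cylinders $|\nabla\phi_k^r|\le C/\sigma$, on cross-sections of area $O(\sigma^2)$. So $E_k^r-\nabla\Phi_k$ is bounded in $L^2$, uniformly in $r$.

The difference $J_l^r-\sum_aI_{la}W_a$ is the sum of two terms. One is a fixed divergence-free field in $L^{6/5}$. The other is the curl of $\sum_i1_{Z_i}(\zeta^*\alpha_{li}-\alpha_{li})$, a field that is bounded in $L^2$ by (11). Both terms are supported in the unit ball.

**Shrinking.** Use $\varrho^{-1}E_k^r(x/\varrho)$ and $\varrho^{-2}J_l^r(x/\varrho)$ in the ball of radius $\varrho$. By scaling and (10), the sum of the squared norms of the changes is at most
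$$C\varrho+\varrho^{-1}\sum_k\|\operatorname{curl}E_k^r\|_2^2,$$
with $C$ independent of $r$ and $\varrho$. Choose first $\varrho$ and then $r$ small. ∎

### 3.2 Proof of Lemma 5

Write $E_k\cdot J_l=r_{kl}+\operatorname{div}S_{kl}$ with almost minimal $L^1$ norms. Since $E_k\cdot J_l$ is smooth, mollification allows us to take $r_{kl},S_{kl}\in C_c^\infty(U)$.

We use the cubic lattice $\tau\mathbb Z^3$, where $\tau$ is small and divides the period of $X$ if there is one. Orient its edges along the unit vectors $\mathbf e_i$. On each edge take coordinates $(t,y)$ with $0<t<\tau$, and let $\sigma(t)=\tau\sigma_1(t/\tau)$. Here $\sigma_1$ is a fixed smooth function with $|\sigma_1'|\le1$ and $0<\sigma_1(t)\le\min(t,1-t)$, with equality near both ends.

The spindles $\{|\zeta|\le1/2\}$ of different edges meet only at vertices, and near the vertices they are cones. The fields $\zeta^*\alpha$ grow at most like the inverse distance to a vertex. Hence the identity in (11) holds in distributions across the vertices.

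**Step 1: wires.** Fix a small $\varepsilon>0$. Choose $\Theta\in C_c^\infty(\{|\zeta|<1/2\})$ with $\|\Theta\|_{H^1(\mathbb R^2)}\le\varepsilon$ and $\Theta=1$ near some closed disc $\Delta$.

Choose a smooth map $Y$ with $|DY|\le C$ that equals $z$ near each vertex $z$ and is the identity outside the balls $B(z,\varepsilon\tau)$. Let $x_\gamma$ be the midpoint of the edge $\gamma$, and put
$$\Psi=Y+\sum_\gamma\Theta(\zeta_\gamma)(x_\gamma-Y),\qquad E_k^\tau=\sum_{i=1}^3(E_{k,i}\circ Y)\,\nabla\Psi_i.$$
By (11), the mean square of $D\Psi-\mathrm{Id}$ over each lattice cell is at most $C\varepsilon^2$. The same holds for $DY-\mathrm{Id}$. Since $\operatorname{curl}E_k^\tau=\sum_i\nabla(E_{k,i}\circ Y)\times\nabla\Psi_i$, we obtain
$$\|E_k^\tau-E_k\|_V\le C(E_k)(\varepsilon+\tau).$$
Away from the vertices, $E_k^\tau$ vanishes near the cores $\{\zeta_\gamma\in\Delta\}$.

Choose a bump $g_0$ of integral $1$ in a small subdisc of $\Delta$. Put
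$$\mathcal W_i=\tau^2\sum_{\gamma\parallel\mathbf e_i}W_\gamma[g_0],\qquad J_l^\tau=\sum_{i=1}^3(J_{l,i}\circ Y)\,\mathcal W_i.$$
This is a conical version of the Mikado fields of [5]. Each $\mathcal W_i$ is a fixed periodic field in $L^{4/3}_{\rm loc}$, evaluated at $x/\tau$. It is divergence free and has mean $\mathbf e_i$.

Thus $J_l^\tau\rightharpoonup J_l$ in $L^{4/3}$ as $\tau\to0$, and $\operatorname{div}J_l^\tau$ is bounded in $L^{4/3}$. On bounded sets $L^{4/3}$ embeds compactly in $H^{-1}$. By (10), $J_l^\tau\to J_l$ in $V^*$.

Near a vertex $z$ the fields have the form required in Lemma 6. The wire leaving $z$ in direction $\pm\mathbf e_i$ has potential $\pm\frac\tau2E_{k,i}(z)$ and outgoing current $\pm\tau^2J_{l,i}(z)$. So the first sum in (12) vanishes. The second sum, which we call the $(k,l)$-*power* at $z$, equals $\tau^3(E_k\cdot J_l)(z)$.

**Step 2: cables that cancel the power.** In a disc fix two bumps $g_\pm$ of integral $1$, supported in disjoint closed subdiscs. Fix compactly supported $\alpha$ and $\theta$ with $\operatorname{curl}\alpha=g_+-g_-$, with $\theta=1$ near the first subdisc, and with $\theta=0$ near the second.

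The norms $\|\nabla\theta\|_2$ and $\|\alpha\|_2$ are invariant under dilations, when $\alpha$ is transformed as a 1-form. So we can place any number of disjoint copies of this configuration in $\Delta$, away from the subdisc of $g_0$, with the same norms.

A *$(k,l)$-cable* on an edge, with voltage $v$ and current $I$, uses one copy of its own. It adds
$$v\,\nabla(\theta\circ\zeta)\ \text{ to }E_k,\qquad I\operatorname{curl}\zeta^*\alpha\ \text{ to }J_l.$$
It adds $vI$ to the $(k,l)$-power at the initial vertex and $-vI$ at the final vertex. No other power changes, because its two leads carry opposite currents and all other potentials agree on them. By (11), the sum of the squared norms of the additions, which we call the cost, is at most $C\tau(v^2+I^2)$.

A *stub* is a cable whose current is multiplied by $\chi(t/\tau)$, where $\chi=1$ near $0$ and $\chi=0$ near $1$. It changes the power only at the initial vertex. Since
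$$\chi\operatorname{curl}\zeta^*\alpha=\operatorname{curl}(\chi\,\zeta^*\alpha)-\nabla\chi\times\zeta^*\alpha,$$
its cost is at most $C(\tau v^2+I^2/\tau)$.

On each edge $[z,z+\tau\mathbf e_i]$ put a $(k,l)$-cable with $vI=-\tau^2S_{kl,i}(z)$ and $|v|=|I|$. The remaining $(k,l)$-power at $z$ is
$$\pi_{kl}(z)=\tau^3r_{kl}(z)+O(\tau^4).$$
It vanishes except at $O(\tau^{-3})$ vertices. Cancel it by a stub on $[z,z+\tau\mathbf e_1]$ with $vI=-\pi_{kl}(z)$ and $|I|=\tau|v|$.

Different cables and stubs occupy disjoint sets, so their costs add, by (10). The total cost is at most
$$C\sum_{k,l,z}\big(\tau^3|S_{kl}(z)|+|\pi_{kl}(z)|\big)=C\sum_{k,l}\big(\|S_{kl}\|_1+\|r_{kl}\|_1\big)+o(1).$$

**Step 3: junctions.** Now (12) holds at every vertex, and the supports of the fields and of the currents meet only at finitely many vertices. For small $\tau$ the currents are compactly supported in $U$. Apply Lemma 6 at these vertices. Choosing $\varepsilon$, then $\tau$, then the junction errors small proves the lemma. ∎

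## 4. Sufficiency in Theorem 1

### 4.1 Waves on thin sheets

Fix unit vectors $n_1,\dots,n_N$. Choose $k_a^m\in\eta^{-1}\mathbb Z^3$, with $\eta=1$ if $X=\mathbb R^3$, such that $|k_a^m|\to\infty$ and $n_a^m=k_a^m/|k_a^m|\to n_a$.

Choose smooth $1$-periodic functions $\gamma_a^m$ with mean $0$ and mean square $1$. Take them bounded by $Cm^{a/2}$ and supported in one interval of length $m^{-a}$ per period. Put $g_a(x)=\gamma_a^m(k_a^m\cdot x)$, suppressing the index $m$.

The $g_a$ are bounded in $L^2_{\rm loc}$. In $L^1_{\rm loc}$ we have $g_a=O(m^{-a/2})$, and $g_ag_b=O(m^{(a-b)/2})$ for $a<b$. Hence
$$g_a\to0,\qquad g_ag_b\to0\ \ (a\ne b)\qquad\text{in }L^1_{\rm loc}. \tag{13}$$

Taking primitives gives functions $G_a$ and $\Gamma_a$ that tend to $0$ uniformly and satisfy $\nabla G_a=g_an_a^m$ and $\nabla\Gamma_a=(g_a^2-1)n_a^m$. Let $w,p\in C_c^\infty(U)$ with $w$ scalar and $p\perp n_a$. Then
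$$\|(g_a^2-1)w\|_\flat\to0,\qquad\|\operatorname{div}((g_a^2-1)p)\|_\flat\to0,\qquad\|g_ap\|_{V^*}\to0. \tag{14}$$
The first limit follows from $(g_a^2-1)w=\operatorname{div}(\Gamma_awn_a^m)-\Gamma_an_a^m\cdot\nabla w$. For the other two write $p=n_a\times h$. Then $(g_a^2-1)p=\operatorname{curl}(\Gamma_ah)+o(1)$ in $L^1$, and $g_ap=\operatorname{curl}(G_ah)+o(1)$ in $L^2$.

An *amplitude* is a family $(u_a,p_a)_a$ in $C_c^\infty(U)$ with $u_a$ scalar and $p_a\perp n_a$. Put
$$T_mu=\sum_ag_au_an_a,\qquad T_m'p=\sum_ag_a\,p_a\times n_a.$$
These fields tend weakly to $0$ in $L^2$. Their squared norms tend to $\sum_a\|u_a\|_2^2$ and $\sum_a\|p_a\|_2^2$.

**Proposition 7.** *Let $E_k,J_l$ be as in Lemma 5, and let $(u_k,b_k)$ and $(\rho_l,p_l)$ be amplitudes. Define $\delta\ge0$ by*
$$\delta^2=\sum_{k,l}\Big\|E_k\cdot J_l-\sum_a\big[u_{ka}\rho_{la}+b_{ka}\cdot p_{la}-\operatorname{div}(u_{ka}p_{la})\big]\Big\|_\flat.$$
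*Then there are smooth conductors $\Sigma_m\subset U$, fields $E_k^m$ vanishing near $\Sigma_m$, and currents $J_l^m$ supported in $\Sigma_m$, such that*
$$E_k^m\approx E_k+T_mu_k,\qquad\operatorname{curl}E_k^m\approx\operatorname{curl}E_k+T_m'b_k\qquad\text{in }L^2,$$
$$J_l^m\approx J_l-T_m\rho_l-\operatorname{curl}T_m'p_l\qquad\text{in }V^*.$$
*All errors have norm at most $C\delta+o(1)$, with an absolute constant $C$.*

*Proof.* Put
$$\tilde E_k=\sum_a[\nabla(G_au_{ka})-G_ab_{ka}],\qquad\tilde J_l=T_m\rho_l+\operatorname{curl}T_m'p_l.$$
In $L^2$ we have $\tilde E_k=T_mu_k+o(1)$ and $\operatorname{curl}\tilde E_k=T_m'b_k+o(1)$.

By (9) and (13), $\tilde E_k\cdot J_l$ and $E_k\cdot\tilde J_l$ tend to $0$ in $\|\cdot\|_\flat$. Using also $n_a\times(p_{la}\times n_a)=p_{la}$, we get in the same norm
$$\tilde E_k\cdot\tilde J_l=\sum_a\big[g_a^2(u_{ka}\rho_{la}+b_{ka}\cdot p_{la})-\operatorname{div}(g_a^2u_{ka}p_{la})\big]+o(1).$$
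By (14) we may replace $g_a^2$ by $1$. Hence
$$\sum_{k,l}\|(E_k+\tilde E_k)\cdot(J_l-\tilde J_l)\|_\flat\to\delta^2.$$
For each $m$, apply Lemma 5 to the smooth fields $E_k+\tilde E_k$ and $J_l-\tilde J_l$. ∎

### 4.2 End of the proof of Theorem 1

Assume (2). Fix a neighbourhood $U$ of $D$ and $\delta>0$. Write $J_l=F_l+\operatorname{curl}H_l$, where $F_l,H_l\in L^2$ have compact support in $U$.

Approximate $E_k$ in $V$, and $F_l,H_l$ in $L^2$, by smooth compactly supported fields. This gives $\hat E_k\in C_c^\infty(X)$ and $\hat J_l\in C_c^\infty(U)$ within $\delta$ of $E_k$ and $J_l$. By (9), we can make $\|\hat E_k\cdot\hat J_l-E_k\cdot J_l\|_\flat$ arbitrarily small.

Let $\kappa\in C_c^\infty$ have small support about $0$ and satisfy $\int\kappa^2=1$. By (9), $(E_k\cdot J_l)*\kappa^2$ is arbitrarily close to $E_k\cdot J_l$ in $\|\cdot\|_\flat$. By (2), this convolution equals
$$\int\Big[\kappa^2(\cdot-x)(\lambda_lu_ku_l+p_k\cdot p_l)-\operatorname{div}\big(\kappa^2(\cdot-x)\,u_kp_l\big)\Big]d\mu.$$

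Approximate $\mu$ by a finite sum of masses $c_a$ at points $(x^a,u^a,p^a)$ of its support. The resulting Riemann sums converge in $\|\cdot\|_\flat$. By the definition of $\mathcal P$ there is a unit vector $n_a$ orthogonal to all $p_k^a$. Define amplitudes by
$$u_{ka}=\sqrt{c_a}\,\kappa(\cdot-x^a)\,u_k^a,\qquad p_{ka}=b_{ka}=\sqrt{c_a}\,\kappa(\cdot-x^a)\,p_k^a,\qquad\rho_{ka}=\lambda_ku_{ka}.$$
If the approximations are fine enough, Proposition 7 applies to $\hat E_k,\hat J_l$ with defect at most $\delta$, and
$$\sum_a\big(\|u_{ka}\|_2^2+\|p_{ka}\|_2^2\big)\le\int(u_k^2+|p_k|^2)\,d\mu+\delta.$$

The oscillating terms cancel in $A_{\lambda_k}E_k^m+J_k^m$. So this source is within $O(\delta)+o(1)$ of $f_k$. The pair $(E_k^m-E_k,\operatorname{curl}(E_k^m-E_k))$ is within $O(\delta)+o(1)$ of the weakly null pair $(T_mu_k,T'_mp_k)$.

Let $\delta\to0$ and let $U$ shrink to $D$. The weak topology is metrizable on bounded sets, so a diagonal sequence gives attainability and (3). This proves (a).

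For (b), necessity follows from (a). Conversely, the limits of resolvents of conductors concentrating on $D$ form a compact set. By (a), any finite number of values $R(\lambda_k)f_k$ is matched by some element of this set. The finite intersection property shows that $R$ belongs to it. ∎

## 5. Proof of Theorem 2

### 5.1 Translation-invariant limits satisfy condition 3

Let $R$ be a limit of resolvents of conductors concentrating on $D$, and assume that $R$ commutes with translations in $\mathbb R^d$.

This holds if the conductors generate a law. It also holds if they are periodic with periods tending to $0$, since every translation is a strong limit of translations by periods.

Then $R$ preserves Fourier modes. Let $\mathcal L_R(\lambda,\xi)$ be the set of pairs $(e,j)$ belonging to $E=R(\lambda)f$ and $J=f-A_\lambda E$, with $f$ in mode $\xi$. We have $E+A_\lambda^{-1}J=A_\lambda^{-1}f$. The trace of the right side is arbitrary, and the trace of the left side is a linear function of $(e,j)$. Hence $\dim\mathcal L_R(\lambda,\xi)\ge d$.

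Fix a finite set $\mathcal F$ of pairs $(\lambda,\xi)$. Choose finitely many solutions whose pairs $(e,j)$ span the spaces $\mathcal L_R$ on $\mathcal F$, and add their complex conjugates. Apply Theorem 1 to their real and imaginary parts. By linearity each complex solution receives complex functions $u,p$ on the support of $\mu$. For a solution in mode $\xi$, multiply these functions by $\chi_{-\xi}(x)$.

Take two of the solutions, and mark one with primes. Formula (2) for $\langle J',\varphi\bar E\rangle$, with $\varphi=\chi_{\xi-\xi'}$ near $D$, gives
$$j'\cdot\bar e=\int\big[\lambda'u'\bar u+p'\cdot\bar p-i\,\bar u\,(\xi'-\xi)\cdot p'\big]\,d\mu.$$
There are finitely many continuous integrands. By Carathéodory's theorem we may replace $\mu$ by a finite sum of atoms. Absorbing the weights, we get
$$j'\cdot\bar e=\sum_a\big[\lambda'u_a'\bar u_a+p_a'\cdot\bar p_a-i\,\bar u_a\,(\xi'-\xi)\cdot p_a'\big]. \tag{15}$$
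For each $a$, all the vectors $p_a$ lie in the complexification of one real plane $\Pi_a$.

If $d=2$, replace each atom by two atoms with plane $\mathbb R^2$, carrying $(u_a,(p_{a,1},p_{a,2}))$ and $(0,(p_{a,3},0))$. This preserves (15), because $\xi$ and $\xi'$ are horizontal.

Identity (15) says exactly that the first vector in (4), formed from any of our solutions, is orthogonal to the second vector in (4), formed from any of them. The complex span of the first vectors is invariant under conjugation. So it is $\mathcal M_{\mathbb C}$ for a real subspace $\mathcal M$.

Thus on $\mathcal F$ the law $\mathcal L_R$ is contained in a plate law, and by dimension the two coincide. In particular $\dim\mathcal L_R=d$ and $j\cdot\bar e\ge0$ on $\mathcal L_R$. This inequality gives uniqueness for the effective problem. So the conductors generate $\mathcal L_R$, and by the definition they generate no other law.

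This proves the first assertion of the theorem and $2\Rightarrow3$. The implication $1\Rightarrow2$ is trivial.

### 5.2 Condition 3 implies condition 1

Let $\mathcal K$ be the set of limits of resolvents of conductors as in condition 1. It is compact, by diagonalization.

First let $\mathcal L$ be a plate law. Let $n_a$ be a unit normal of $\Pi_a$ in $\mathbb R^3$. Fix $\eta$ with $1/\eta\in\mathbb N$, and work on $\mathbb R^3/\eta\mathbb Z^d$.

- If $d=3$, let $U$ be the whole torus and $\kappa=\theta=1$.
- If $d=2$, let $U=\{0<x_3<\eta\}$. Choose $\kappa(x_3)\in C_c^\infty(0,\eta)$ with $\int\kappa^2=1$, and a fixed $\theta(x_3)\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$.

For $(e,u,b)$ in a basis of $\mathcal M$, take the field $\theta e$ with amplitude $(\kappa u,\kappa b)$. For $(-j,\rho,p)$ in a basis of $\mathcal M^\perp$, take the current $\kappa^2j$ with amplitude $(\kappa\rho,\kappa p)$. By orthogonality, and because $\operatorname{div}(\kappa^2u_ap_a)=0$, Proposition 7 applies with $\delta=0$.

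Lift the resulting conductors, fields and currents to $X$, and extend the construction linearly to $\mathcal M_{\mathbb C}$ and $\mathcal M_{\mathbb C}^\perp$.

Let $(e,j,u,p)$ satisfy (4). Let $E^m,J^m$ be the lifted field and current for $b_a=p_a-iu_aP_a\xi$ and $\rho_a=\lambda u_a-i\xi\cdot p_a$. We use the identities
$$\xi\times n_a=(P_a\xi)\times n_a,\qquad\xi\times(p_a\times n_a)=(\xi\cdot n_a)p_a-(\xi\cdot p_a)n_a,$$
and the last limit in (14). They give
$$\begin{aligned}\chi_\xi E^m&=\chi_\xi\theta e+\chi_\xi T_m(\kappa u)+o(1)&&\text{in }L^2,\\ \operatorname{curl}(\chi_\xi E^m)&=\operatorname{curl}(\chi_\xi\theta e)+\chi_\xi T_m'(\kappa p)+o(1)&&\text{in }L^2,\\ \chi_\xi J^m&=\chi_\xi\kappa^2j-\lambda\chi_\xi T_m(\kappa u)-\operatorname{curl}\big(\chi_\xi T_m'(\kappa p)\big)+o(1)&&\text{in }V^*.\end{aligned}$$
Consequently every limit point $R^\eta$ of $R_{\Sigma_m}$ satisfies
$$R^\eta(\lambda)\big(A_\lambda(\chi_\xi\theta e)+\chi_\xi\kappa^2j\big)=\chi_\xi\theta e.$$

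Let $R\in\mathcal K$ be a limit point of $R^\eta$ as $\eta\to0$. For $d=2$ we have $\chi_\xi\kappa^2j\to\chi_\xi j\,\delta(x_3)$ in $V^*$. So for both values of $d$ we get $\mathcal L\subset\mathcal L_R$, and equality follows by dimension.

Now let $\mathcal L$ satisfy condition 3. For a finite set $\mathcal F$, let $\mathcal K_{\mathcal F}$ consist of those $R\in\mathcal K$ with $R(\lambda)(A_\lambda E+J)=E$ for all modes $E,J$ that obey $\mathcal L(\lambda,\xi)$, $(\lambda,\xi)\in\mathcal F$. These sets are closed, and they are nonempty by the preceding argument. They decrease as $\mathcal F$ grows, so they have a common point $R$. Then $\mathcal L_R=\mathcal L$. ∎

## 6. Proof of Theorem 3

**Sufficiency.** Let $\beta^2\le2/3$. Take the three coordinate planes, so that $P_1+P_2+P_3=2\,\mathrm{Id}$, and any fourth plane. Let $\mathcal M$ be parametrized by free $e$, $w\in\mathbb R$ and $b_4\in\Pi_4$ through
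$$u_a=\frac{\beta w}{\sqrt2},\quad b_a=\frac{P_ae}{\sqrt2}\quad(a\le3),\qquad u_4=\sqrt{1-\tfrac32\beta^2}\;w.$$
Then (5) becomes $q(e)=\min_w\{\lambda|w|^2+|e+i\beta w\xi|^2\}$. Its law is $j=e+i\beta w\xi$ with $\lambda w=i\beta\,\xi\cdot j$, which is (6). Theorem 2 applies.

**Necessity.** By Theorem 2, (6) agrees with a plate law for $\lambda\in\{1,2\}$ and $|\xi|_\infty\le2\pi$. Any two solutions of (4) satisfy (15). In particular
$$j\cdot\bar e=\lambda|u|^2+|p|^2,$$
so $(u,p)$ depends linearly on $(e,j)$. Below, norms and inner products include the sum over $a$, and inner products are linear in the first slot.

*Transverse modes.* Let $\xi\cdot j=0$, so that $e=j$. Let $(u,p)$ and $(u',p')$ belong to $\lambda=1$ and $\lambda=2$. Using (15) in both orders gives
$$|j|^2=2\langle u',u\rangle+\langle p',p\rangle=\langle u',u\rangle+\langle p',p\rangle.$$
So $\langle p',p\rangle=|j|^2$. Since $|u|^2+|p|^2=|j|^2=2|u'|^2+|p'|^2$, the Cauchy–Schwarz inequality forces $u=0$ and $|p|=|j|$.

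From now on $\lambda=1$. At $\xi=0$ we have $p=Mj$ for an isometry $M=(M_a)_a$. Each matrix $M_a$ satisfies $M_a=P_aM_a$, so
$$\sum_a|\operatorname{tr}M_a|^2\le2\sum_a\|M_a\|_{\rm HS}^2=6. \tag{16}$$
For any transverse mode, comparison with $\xi=0$ in (15) gives $\langle p,Mj\rangle=|j|^2$. Hence $p=Mj$ for all transverse modes.

*A longitudinal mode.* Let $\xi_0=2\pi\mathbf e_1$ and $j_0=\mathbf e_1$. Then $e_0=(1+c)\mathbf e_1$ with $c=4\pi^2\beta^2$. Let $(u,p)$ belong to this mode.

Take this mode as the primed solution in (15), and the mode $\xi=0$, $j=\mathbf e_1$ as the unprimed one. This gives $\langle p,M\mathbf e_1\rangle=1$, so $|p|\ge1$. Since $|u|^2+|p|^2=1+c$, we get $|u|^2\le c$.

Now take the longitudinal mode as the unprimed solution and a transverse mode $(\xi,j)$ as the primed one. With $T=\sum_a\bar u_aM_a$,
$$j\cdot e_0=\langle Mj,p\rangle-i(\xi-\xi_0)\cdot Tj. \tag{17}$$
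Subtracting the case $\xi=0$ shows that $\xi\cdot Tj=0$. Use the pairs $(\xi,j)=(2\pi\mathbf e_r,\mathbf e_s)$ and $(2\pi(\mathbf e_r+\mathbf e_s),\mathbf e_r-\mathbf e_s)$ for $r\ne s$. They give $T=t\,\mathrm{Id}$ for some $t\in\mathbb C$.

For $\xi=0$ and $j=\mathbf e_1$, (17) reads $1+c=1+2\pi it$. By (16),
$$\frac{3c}{2\pi}=|\operatorname{tr}T|\le\sqrt6\,|u|\le\sqrt{6c}.$$
Thus $c\le4\pi^2\cdot\frac23$, that is, $\beta^2\le2/3$. ∎

## 7. Proof of Theorem 4

**Reciprocity is necessary.** Two solutions of (1) with the same $\Sigma$ and $\lambda$ satisfy $\langle f,E'\rangle=\langle f',E\rangle$. This identity passes to the limit, because the sources converge strongly. Since $A_\lambda$ is symmetric, it gives (7).

**The form of $E\cdot J$.** Let $\operatorname{supp}J\subset D$. The functional $\nu(\varphi)=\langle J,\varphi E\rangle$ is bounded on bounded Lipschitz functions.

It vanishes if $\varphi=0$ on $D$. Indeed, $\varphi_\varepsilon=\operatorname{sign}(\varphi)(|\varphi|-\varepsilon)_+$ then vanishes near $D$, and $\varphi_\varepsilon E\to\varphi E$ in $V$.

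Fix $x_0\in D$ and let $\varphi$ be smooth. By quasiconvexity, the Lipschitz constant of $\varphi|_D$ is at most $C\max_D|\nabla\varphi|$. Extending $\varphi|_D-\varphi(x_0)$ with the same bound and Lipschitz constant, we get
$$|\nu(\varphi)-\varphi(x_0)\langle J,E\rangle|\le C\max_D|\nabla\varphi|.$$
By the Hahn–Banach and Riesz theorems there is a vector measure $S$ on $D$ with
$$\nu(\varphi)=\varphi(x_0)\langle J,E\rangle+\int\nabla\varphi\cdot dS.$$

Let $(E_k,J_k)_{k\ge1}$ be dense in $\mathcal L$. By (7) there are measures $r_{kl},S_{kl}$ on $D$ with
$$\langle J_l,\varphi E_k\rangle=\int\varphi\,dr_{kl}+\int\nabla\varphi\cdot dS_{kl},\qquad r_{kl}=r_{lk}. \tag{18}$$

**Every finite matrix of the form (18) is a right side of (2).** Write $S_{kl}=\vartheta|S_{kl}|$ with $|\vartheta|=1$. Place the measure $|S_{kl}|$ on the points with $u_k=1$, $p_l=\vartheta(x)$ and all other components zero. This produces the gradient term in entry $(k,l)$, no other gradient term, and a symmetric term of order zero.

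What remains is a symmetric matrix measure. Write it as $r^+-r^-$ with $r^\pm$ positive semidefinite. Points with $u=0$ and all $p_k$ parallel to $\mathbf e_1$ produce $r^+$. Points with $p=0$ produce $-r^-$, because $\lambda<0$.

**One sequence for all $k$.** For $k\le l$, let $\mu^{kl}$ produce the entries $(k,l)$ and $(l,k)$ of (18) and zero in all other entries, using only the components $k$ and $l$.

For $k<l$ this property is preserved when $(u_k,p_k)$ is multiplied by $s>0$ and $(u_l,p_l)$ by $1/s$. So we may assume
$$\int(u_k^2+|p_k|^2)\,d\mu^{kl}\le2^{-l}\qquad(k<l).$$
The measure $\sum_{k\le l\le K}\mu^{kl}$ then verifies (2) for the first $K$ pairs. For each fixed $k$, the right side of (3) is bounded independently of $K$. Theorem 1 and a diagonal argument give one sequence of conductors that attains every $(E_k,J_k)$. This is (b).

Finally, let $(E,J)$ be a limit as in (a). Its current is supported in $D$. It satisfies (7) with every $(E_k,J_k)$, and hence with all of $\mathcal L$. By maximality it belongs to $\mathcal L$. ∎
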